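# Breit-Wigner envelope and participation ratio of individual eigenfunctions of band random matrices with preferential basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider band random matrices of size $N$ and half-width $b$ with diagonal disorder of strength $W$. For $1\ll W\ll\sqrt b$ we prove that, with probability close to one, every bulk eigenfunction lies under a Breit-Wigner envelope and has inverse participation ratio $\min(N/W^2,\,b^2/W^4)$. The estimates and their range of validity are sharp up to powers of $\ln N$. We also prove that the averaged local spectral density has the Breit-Wigner form whenever $b$ and $W$ are large, whatever their ratio, and find its average over the energy band in closed form.

---

The eigenfunctions of a band random matrix (BRM) of half-width $b$ extend over about $b^2$ sites. This law was found numerically and by supersymmetry [1]. It has recently been proved, on both the delocalized side [2] and the localized side [3].

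The problem of two interacting particles (TIP) in a random potential leads to another ensemble, in which a large random diagonal of strength $W$ is superimposed on a BRM [4]. Its localization length is expected to be of order $b^2/W^2$. Jacquod and Shepelyansky [5] observed that its local spectral density has the Breit-Wigner form. They inferred that the inverse participation ratio (IPR) should be $\xi\sim N/W^\alpha$ with $\alpha=2$ in the delocalized regime, and $\xi\sim b^2/W^\beta$ with $\beta=4$ in the localized one. Their data gave $\alpha\approx1.75$ and $\beta\approx3$, and they asked for a more rigorous derivation. Fyodorov and Mirlin [6] and Frahm and Müller-Groeling [7] recovered the Lorentzian and the predicted exponents for ensemble averages. They used a saddle-point reduction to the $\sigma$-model, which is not rigorous and requires $W^2\ll b$.

Proofs of a Lorentzian profile of eigenfunctions are available for full matrices, that is, for the Rosenzweig-Porter model [8,9], which has no spatial structure. The theorems on BRM [2,3] and on block Anderson models [10] do not cover a large random diagonal and the spiked eigenfunctions it produces.

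Here we treat the ensemble of [5] itself, with a sharp band and uniformly distributed real entries. We show that the Breit-Wigner law needs no condition on $W^2/b$. Our main result is that, for $W^2\ll b$, it also bounds each individual eigenfunction. This yields what is, to our knowledge, the first proof of $\beta=4$, and of $\alpha=2$ up to the localization border.

The matrix is the real symmetric $H=D+V$ with

$$
D_{xy}=\eta_x\delta_{xy},\qquad V_{xy}=\zeta_{xy}/\sqrt{2b+1},\qquad 1\le x,y\le N. \tag{1}
$$

The $\eta_x$ are uniform in $[-W,W]$. The $\zeta_{xy}$ are uniform in $[-1,1]$ for $|x-y|\le b$ and vanish otherwise. All are independent up to symmetry. We denote by $s=1/(6b+3)$ the variance of the entries of $V$ in the band, by $\psi_\lambda,E_\lambda$ the normalized eigenfunctions and eigenvalues, and by $\langle\cdot\rangle$ an average. We put

$$
\rho_{BW}(\omega)=\frac{\Gamma}{2\pi(\omega^2+\Gamma^2/4)},\qquad \Gamma=\frac{\pi}{3W},\qquad g(z)=\frac1{2W}\int_{-W}^W\frac{d\eta}{\eta-z}. \tag{2}
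$$

The letters $C,c$ stand for positive constants independent of $N,b,W$.

We begin with the local spectral density at a site $n$ with $b<n\le N-b$. For an interval $I\subset[-W,W]$ and a Borel set $A$, let

$$
\mathcal P_n(I,A)=\Big\langle\sum_\lambda\psi_\lambda(n)^2\,\mathbf 1\{E_\lambda\in I,\ E_\lambda-H_{nn}\in A\}\Big\rangle. \tag{3}
$$

*Our first result is that for all $W,b\ge1$, uniformly in $N,n,I,A$,*

$$
\Big|\mathcal P_n(I,A)-\int_I\frac{dE}{2W}\int_A\rho_{BW}(\omega-\delta_E)\,d\omega\Big|\le C\theta\ln(2+1/\theta), \tag{4}
$$

*where $\theta=W^{-1/3}+b^{-1/4}$ and $\delta_E=\frac{\Gamma}{2\pi}\ln\frac{W+E}{W-E}$.*

The shift $\delta_E$ was noted in [6]. The estimate (4) includes the region $W^2\gg b$, where the width $\Gamma$ typically contains no directly coupled level. A Lorentzian mean density is also known for a single doorway state in a background of levels [11]. The mechanism used here is Boole's identity, in the form discussed by Aizenman and Warzel [12].

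To prove (4) we may assume $\theta\le1/2$. Let $H^{(n)},D^{(n)},V^{(n)}$ be the matrices with site $n$ deleted. Let $v$ be the off-diagonal part of column $n$, so that $\|v\|\le1$, and put $\Sigma(z)=v^T(H^{(n)}-z)^{-1}v$. The eigenvalues seen from $n$ solve $H_{nn}=E+\Sigma(E)$ and have weights $1/(1+\Sigma'(E))$. A change of variables gives the spectral averaging formula [13]

$$
\int_{\mathbb R}d\eta_n\sum_\lambda\psi_\lambda(n)^2\varphi(E_\lambda)=\int_{\mathbb R}\varphi(E)\,dE,\qquad\varphi\ge0. \tag{5}
$$

Thus, after averaging over $\eta_n$ alone, the energy has a probability density at most $1/2W$. Since $\sum_\lambda\psi_\lambda(n)^2(E_\lambda-H_{nn})^2\le1$, Chebyshev's inequality bounds the weight outside $[-W,W]$ by $C/W$. The density is therefore within $C/W$ of the uniform one in $L^1$, and

$$
\mathcal P_n(I,A)=\frac1{2W}\Big\langle\int_I\mathbf 1_{-A}(\Sigma(E))\,dE\Big\rangle+O(1/W). \tag{6}
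$$

Let $P_z$ be the Cauchy law with center $\operatorname{Re}z$ and half-width $\operatorname{Im}z$. For $k\ge0$ the function $e^{ik\Sigma}$ is bounded and analytic in the upper half-plane, so $\int e^{ik\Sigma}dP_z=e^{ik\Sigma(z)}$. Hence $\Sigma$ maps the law $P_z$ to $P_{\Sigma(z)}$. Take $\gamma=\theta W$. Since $\|\mathbf 1_I*P_{i\gamma}-\mathbf 1_I\|_1\le C\gamma\ln(2+1/\theta)$, we may replace the integrand in (6) by $P_{\Sigma(E+i\gamma)}(-A)$, within the error allowed in (4).

At $z=E+i\gamma$ we have

$$
\Sigma(z)=v^T(D^{(n)}-z)^{-1}v-v^T(H^{(n)}-z)^{-1}V^{(n)}(D^{(n)}-z)^{-1}v .
$$

The first term has mean $2bs\,g(z)$ and variance at most $C/b\gamma^2$. The second has mean modulus at most $\gamma^{-2}$, because $V^{(n)}$ is independent of $v,D$ and $\langle(V^{(n)})^2\rangle\le1$. Therefore $\langle|\Sigma(z)-g(z)/3|\rangle\le C\theta/W$. Moreover,

$$
|g(z)-g(E+i0)|\le\frac{\theta}{W-|E|},\qquad \frac{g(E+i0)}3=-\delta_E+\frac{i\Gamma}2 .
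$$

The total variation distance between $P_w$ and $P_{w'}$ is at most $\min(1,C|w-w'|/\operatorname{Im}w')$. Integration over $E$ now gives (4).

The shift is of the same order as the width, so it survives in the average over the band. For uniform $E$, Euler's beta integral gives $\langle e^{it\delta_E}\rangle=(\Gamma t/2)/\sinh(\Gamma t/2)$. Multiplication by $e^{-\Gamma|t|/2}$ gives $\Gamma|t|/(e^{\Gamma|t|}-1)$. Hence, for large $W$ and $b$, the local spectral density averaged over all energies is close in total variation to

$$
\rho_W(\omega)=\frac\Gamma\pi\sum_{k\ge1}\frac{k^2\Gamma^2-\omega^2}{(k^2\Gamma^2+\omega^2)^2}. \tag{7}
$$

This curve has the tails of $\rho_{BW}$, but its maximum is only $\pi^2/12$ times that of $\rho_{BW}$.

We now turn to individual eigenfunctions and their IPR $\xi_\lambda=(\sum_x\psi_\lambda(x)^4)^{-1}$. Put

$$
l=b^2/W^2,\qquad N_l=\min(N,l),\qquad \Lambda=\lceil(\ln N)^2\rceil,\qquad R=\lceil\Lambda^{12}l\rceil .
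$$

Fix $0<\kappa<1$, on which constants may now depend. *Our main result is that there are $W_0,N_0,c$, depending only on $\kappa$, with the following property. If*

$$
N\ge N_0,\qquad W\ge W_0,\qquad \Lambda^{40}W^2\le b\le N, \tag{8}
$$

*then with probability at least $1-e^{-c\Lambda}$ every eigenfunction with $|E_\lambda|\le(1-\kappa)W$ satisfies*

$$
\psi_\lambda(x)^2\le\Lambda^{61}\,\frac{W}{N_l}\,\rho_{BW}(E_\lambda-H_{xx})\quad\text{for all }x, \tag{9}
$$

$$
\sum_{|x-x_\lambda|>2R}\psi_\lambda(x)^2\le e^{-\Lambda}, \tag{10}
$$

$$
\Lambda^{-61}\le\frac{\xi_\lambda}{\min(N/W^2,\ b^2/W^4)}\le\Lambda^{86}, \tag{11}
$$

*where $x_\lambda$ is a site at which $|\psi_\lambda|$ is largest.*

The idea is to replace each $\eta_x$ by a strongly absorbing potential and then restore the true values one at a time. Flux conservation limits the variance of each step to about $1/b^2$. The self-energy is of size $1/W$, so it remains stable for about $b^2/W^2$ steps.

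Several ingredients are borrowed. Absorbing potentials appear in Lloyd's model [14], replacement with matched moments is Lindeberg's method [15], and the use of forward and backward martingales follows [16]. Resolvent martingales were used in [8], and the passage from fluctuations to decay is in the spirit of [3]. Our absorbing block plays the role of the pinning field in hyperbolic $\sigma$-models [17]. A related site-by-site strategy was developed for the weakly disordered Anderson model in $d\ge3$ [18].

We say that an event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-c\Lambda}$. Any $N^C$ such events hold together w.o.p. We use the standard inequalities of Chernoff, Hoeffding, Paley-Zygmund and Hanson-Wright [19]. We also use Freedman's inequality [20]: a martingale started at zero, with increments bounded by $K$ and total conditional variance at most $S$, has final modulus at most $C(\sqrt{\Lambda S}+\Lambda K)$ w.o.p. We write $\mathcal N_x$ for the set of sites within distance $b$ of $x$, and $\|u\|_J^2=\sum_{y\in J}|u_y|^2$.

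We first construct the absorbing potentials. Fix an energy $|E|\le(1-\kappa)W$ and a site $o$. Two cases will be treated together.

- In the *absorbing case*, $\epsilon_x=N^{-2}+\epsilon\mathbf 1_B(x)$, where $\epsilon=\Lambda^{30}W/b$ and $B=\{x:|x-o|\le2b\}$.
- In the *lossless case*, $\epsilon_x=0$ and $o=N$.

In both cases $\epsilon_x\le1/W$. The function $g$ continues analytically from above to the disc $|z-E|\le\kappa W/2$. There $|g^{(k)}|\le C/W^{k+1}$ for $k\le3$, and $\operatorname{Im}g(E)=\pi/2W$. For large $W_0$, the contraction principle on $\max_x|\sigma_x|\le1$ therefore solves the Pastur equations

$$
\sigma_x=s\sum_{y\in\mathcal N_x}g(w_y),\qquad w_x=E+i\epsilon_x+\sigma_x, \tag{12}
$$

with $|\sigma_x|\le C/W$ and $\operatorname{Im}\sigma_x\ge c/W$. Put $\mu_x=1/(\eta_x-w_x)$.

There exist random variables $\nu_x$, independent of each other and of $H$, such that

$$
|\nu_x|\le C/W,\qquad\operatorname{Im}\nu_x\ge c/W,\qquad\langle\nu_x^k\rangle=\langle\mu_x^k\rangle\quad(k=1,2,3). \tag{13}
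$$

Indeed, $\operatorname{Re}(a_1z+a_2z^2+a_3z^3)$ is bounded below on the upper half-plane only if it is a nonnegative multiple of $\operatorname{Im}z$. By separation, the convex hull of $\{(z,z^2,z^3):\operatorname{Im}z>0\}$ is the whole open half-space $\operatorname{Im}z_1>0$ of $\mathbb C^3$. The vectors $(W^k\langle\mu_x^k\rangle)_{k\le3}$ stay in a compact subset of this half-space that depends only on $\kappa$. That subset lies in the convex hull of finitely many points $(z,z^2,z^3)$. We take these $z$ as the values of $W\nu_x$.

A *configuration* is a diagonal matrix $m$ in which each site is *closed* ($m_x=\mu_x$), *open* ($m_x=\nu_x$) or *removed* ($m_x=0$). With $Q=-V-\operatorname{diag}(\sigma_x)$, define the symmetric matrices

$$
T=Q(1-mQ)^{-1}=Q+QGQ,\qquad G=(1-mQ)^{-1}m=m+mTm. \tag{14}
$$

On the sites not removed, $G=(m^{-1}-Q)^{-1}$. If all sites are closed, $G=(H-E-i\operatorname{diag}\epsilon_x)^{-1}$.

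The absorption $a_x=-\operatorname{Im}(1/m_x+\sigma_x)$ equals $\epsilon_x$ at closed sites and lies between $cW$ and $CW$ at open ones. We set $a_x=0$ at removed sites. All inverses exist almost surely, since $\det(m^{-1}-Q)$ is a polynomial in the closed $\eta_x$ whose top coefficient is the determinant of the strictly absorbing open block.

For a source site $x$ that is not removed, put

$$
f=Te_x,\qquad u=Ge_x/m_x=e_x+mf,\qquad\Phi=\sum_{y\ne x}a_y|u_y|^2, \tag{15}
$$

so that $f=Qu$. The resolvent identity and $\operatorname{Im}u^*Vu=0$ give two forms of flux conservation:

$$
G^*aG=\operatorname{Im}G,\qquad\Phi=\operatorname{Im}\big[\bar u_x(T_{xx}+\sigma_xu_x)\big]. \tag{16}
$$

The first implies $\|a^{1/2}Ga^{1/2}\|\le1$, so the restriction of $G$ to open sites has norm at most $C/W$. By (15) and the second, $|T_{xx}|\le1/W$ implies $|u_x|\le C$ and $\Phi\le C/W$.

A superscript $Y$ means that the sites of a set $Y$ are removed, and $m_Y$ is the part of $m$ supported on $Y$. When a single site $n$ is removed we use a hat and write $\tau=\hat T_{nn}$. From (14),

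$$
T-T^Y=Tm_YT^Y,\qquad T_{xy}=\hat T_{xy}+\hat T_{xn}\hat T_{ny}X(m_n),\qquad X(m_n)=\frac{m_n}{1-m_n\tau}. \tag{17}
$$

Note that $X(\mu_n)=1/(\eta_n-w_n-\tau)$. For fixed $|\tau|\le1/(\Lambda W)$ we thus have

$$
\begin{gathered}
|X(\mu_n)|\le CW,\qquad c\le\langle|X(\mu_n)|^2\rangle\le C,\qquad|\langle X(\mu_n)^2\rangle|\le C/W^2,\\
|X(\nu_n)|\le C/W,\qquad|\langle X(\mu_n)\rangle-\langle X(\nu_n)\rangle|\le C|\tau|^3 .
\end{gathered} \tag{18}
$$

The two averages in the first line equal $\operatorname{Im}g(z)/\operatorname{Im}z$ and $g'(z)$ at $z=w_n+\tau$. The last bound follows from (13) by Taylor expansion in $\tau$.

Order the sites as $n_1,\dots,n_N$ by nonincreasing distance from $o$. In *configuration $t$* the sites $n_1,\dots,n_t$ are closed and the others are open. If $t(x)$ is the time at which $x$ is closed, then $|t(x)-t(y)|\le2|x-y|+1$. In the lossless case $n_t=t$, and we follow the process only for $t\le N-b$.

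We need three preliminary facts, each valid w.o.p. The first is that $\|V\|\le C$ and that the $\eta_y$ are evenly spread. The norm bound follows by applying the usual estimate [19] to each $b\times b$ block of $V$. By Chernoff's inequality on a grid of energy cells, among any $\lfloor b/4\rfloor$ consecutive sites the number of $\eta_y$ in any subinterval of $[-W,W]$ of length $1/W$ lies between $cb/W^2$ and $Cb/W^2$. It follows that $\sum_{y\in\mathcal N_n}|m_y|^2\le Cb$ in every configuration. We call $y$ *resonant* if $|\eta_y-E|\le1/W$, in which case $|\mu_y|\ge cW$.

The second fact concerns *groups*, by which we mean $\Lambda$ consecutive sites or $\Lambda$ successive resonant sites. For every configuration $t$, source $x$, site $n\ne x$ and group $Y\not\ni x$,

$$
|\hat f_n|^2\le\Lambda s\|\hat u\|^2_{\mathcal N_n},\qquad\quad |f^Y_y|^2\ge\tfrac12s\|u^Y\|^2_{\mathcal N_y}\ \text{ for some }y\in Y. \tag{19}
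$$

To see this, condition on all $\eta,\nu$ and on the entries of $V$ outside the rows and columns of $Y$. This fixes $u^Y$, which vanishes on $Y$. The variables $f_y^Y=-(Vu^Y)_y$, $y\in Y$, are then independent, with mean squares $s\|u^Y\|^2_{\mathcal N_y}$. By the Paley-Zygmund inequality, each satisfies the second bound with probability at least $c$. The first bound is Hoeffding's inequality, with the same conditioning for $Y=\{n\}$.

The third fact is the initial estimate. If all sites within $2\Lambda b$ of $x$ are open in configuration $t$, then

$$
|T_{xy}|\le C\Lambda b^{-1/2}\qquad\text{for }|x-y|\le2b. \tag{20}
$$

To prove it, consider

$$
\tau_y=T^{\{y\}}_{yy}=-V_{yy}-\sigma_y+(VG^{\{y\}}V)_{yy}.
$$

If $\mathcal N_y$ is open, the norm bound after (16) gives $|\tau_y|\le C/W$. The Hanson-Wright inequality replaces the last term by $s\sum_{z\in\mathcal N_y}G^{\{y\}}_{zz}$, with error $C\Lambda b^{-1/2}$. Replacing $G^{\{y\}}$ by $G$ costs at most $Cs/W$, since their difference has rank one.

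If all sites within $2b$ of $y$ are open, then $G_{zz}=\nu_z/(1-\nu_z\tau_z)=\nu_z+O(|\tau_z|/W^2)$ for $z\in\mathcal N_y$. By (12), (13) and Hoeffding's inequality, $s\sum_{z\in\mathcal N_y}\nu_z=\sigma_y+O(\Lambda b^{-1/2})$. Hence, for large $W_0$,

$$
|\tau_y|\le\tfrac12\max_{z\in\mathcal N_y}|\tau_z|+C\Lambda b^{-1/2}.
$$

Iterating $\Lambda$ times proves (20) for $T_{xx}=\tau_x/(1-\nu_x\tau_x)$. For $y\ne x$, use $T_{yx}=f_y^{\{y\}}/(1-\nu_y\tau_y)$ and (19). Here $\|u^{\{y\}}\|_{\mathcal N_y}\le C$ by the same norm bound.

The key step is to show that the site about to be closed carries only its share of the flux. Work in configuration $t-1$, put $n=n_t$, and suppose that

$$
|T_{yy'}|\le\Lambda^{-4}/W\qquad\text{for all }y,y'\in\mathcal N_n. \tag{21}
$$

Let $x\neq n$ be any source. Let $Y\subset\mathcal N_n$ be either $\{n\}$ or a group avoiding $x$, and put $F=\max_{y\in Y}|f_y^Y|$. We have $f-f^Y=Tm_Yf^Y$ and $u-u^Y=m(f-f^Y)+m_Yf^Y$. Using $|m_y|\le CW$, $\sum_{\mathcal N_n}|m_y|^2\le Cb$ and (8), we obtain

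$$
\max_{y\in\mathcal N_n}|f_y-f_y^Y|+\sqrt s\,\|u-u^Y\|_{\mathcal N_n}\le C\Lambda^{-3}F. \tag{22}
$$

Together with (19) this gives

$$
|\hat T_{nx}|^2\le2\Lambda s\|u\|^2_{\mathcal N_n},\qquad\quad s\|u\|_J^2\le C\max_{y\in Y}|f_y|^2. \tag{23}
$$

The second bound holds for every such group $Y$ and every $J\subset\mathcal N_n\cap\bigcap_{y\in Y}\mathcal N_y$.

Suppose that $r=|n-o|\ge3\Lambda$. We take $n<o$, the other case being its mirror image. The $h=\min(r,\lfloor b/4\rfloor)$ sites following $n$ are open, and they contain at least $h/3\Lambda$ disjoint groups avoiding $x$. On these groups $|f_y|^2\le CWa_y|u_y|^2$. Summing the second bound of (23) over them, with $J_1=\{y\in\mathcal N_n:y\ge n-3b/4\}$, we find

$$
s\|u\|^2_{J_1}\le C\Lambda W\Phi/h .
$$

If $J_1\ne\mathcal N_n$, the interval $[n-b/2,n)$ lies in $J_1$ and is closed. It contains at least $cb/(\Lambda W^2)$ disjoint resonant groups avoiding $x$, on which $|f_y|\le C|u_y|/W$. Summing over these groups, with $J_2=\{y\in\mathcal N_n:y\le n\}$, gives $\|u\|_{J_2}^2\le C\Lambda\|u\|^2_{J_1}$. Since $J_1\cup J_2=\mathcal N_n$, the first bound of (23) yields

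$$
|\hat T_{nx}|^2\le\frac{C\Lambda^3W\Phi}{\min(b,r)}. \tag{24}
$$

Close to $o$ the absorbing block takes over from the open sites. In the absorbing case with $r\le b$ we have $\mathcal N_n\subset B$, so $\|u\|^2_{\mathcal N_n}\le|u_x|^2+\Phi/\epsilon$. Define

$$
j_*=bW\epsilon=\Lambda^{30}W^2,\qquad j_t=\min\big(b,\max(j_*,|n_t-o|)\big),\qquad j_0=b .
$$

The sequence $j_t$ is nonincreasing, and $j_t=b$ in the lossless case. We use (24) for $r\ge j_*$ and the first bound of (23) for $r<j_*$. Then (21) and $|T_{xx}|\le1/W$ together imply

$$
|\hat T_{nx}|^2\le\Lambda^4/j_t. \tag{25}
$$

We can now control the whole process. Let $L=l/\Lambda^{30}$, so that $L\ge b$. We claim that w.o.p., for all pairs with $|x-y|\le2b$ and $t(x)\le t(y)$, and all times $t\le t(x)+10L$, configuration $t$ satisfies

$$
|T_{xy}|\le\Lambda^6\Delta,\qquad\Delta^2=\frac{(t-t(x))_+}{b^2}+\frac1{j_t}\le\frac{11}{j_*}. \tag{26}
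$$

For $t\le t_0=\max(0,t(x)-5\Lambda b)$ this follows from (20). At a later step $k$, with $n=n_k$, formula (17) shows that $T_{xy}$ changes by $\hat T_{xn}\hat T_{ny}[X(\mu_n)-X(\nu_n)]$. Call the step *regular* if

$$
n\notin\{x,y\},\qquad|\tau|\le2\Lambda^6j_k^{-1/2},\qquad|\hat T_{xn}\hat T_{ny}|\le\Lambda^4/j_k .
$$

Let $p_k=\hat T_{xn}\hat T_{ny}$ at regular steps and $p_k=0$ otherwise. The total change at the regular steps $t_0<k\le t$ is

$$
\sum_kp_k\big[X(\mu_n)-\langle X(\mu_n)\rangle\big]-\sum_kp_k\big[X(\nu_n)-\langle X(\nu_n)\rangle\big]+\sum_kp_k\big[\langle X(\mu_n)\rangle-\langle X(\nu_n)\rangle\big], \tag{27}
$$

where the averages are taken at fixed $\tau$.

The quantities $p_k$ and $\tau$ depend only on $V$, on the $\eta$ of earlier sites and on the $\nu$ of later sites. Given $V$ and all $\nu$, the first sum is therefore a martingale. Given $V$ and all $\eta$, the second is a martingale when read backwards.

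Each distance from $o$ occurs at most twice, so

$$
\sum_{t_0<k\le t}j_k^{-2}\le\frac{t-t_0}{b^2}+\frac C{j_t}\le C\Lambda\Delta^2 .
$$

By (18), both martingales have total conditional variance at most $C\Lambda^9\Delta^2$ and increments at most $CW\Lambda^4/j_t\le C\Lambda^4\Delta$. Freedman's inequality bounds them by $C\Lambda^5\Delta$ w.o.p., simultaneously for all $x,y,t$. The third sum is at most

$$
C\Lambda^{22}\sum_k j_k^{-5/2}\le C\Lambda^{23}\Delta/j_*\le\Delta .
$$

On the intersection of the events obtained so far, we prove (26) by induction on $t$. Suppose it holds for all pairs before time $t$, and consider a step $t_0<k\le t$. Since $\Lambda^6\Delta\le C\Lambda^{-9}/W$, configuration $k-1$ satisfies (21) and $|T_{xx}|,|T_{yy}|\le1/W$. Also $\tau=T_{nn}/(1+\nu_nT_{nn})$ obeys $|\tau|\le2\Lambda^6j_k^{-1/2}$.

By (25), the step is therefore regular unless $n\in\{x,y\}$. Each of these at most two exceptional steps changes $T_{xy}$ by at most $CW\Lambda^{12}/j_k\le\Delta$. Adding the initial value (20) and the sum (27), we get $|T_{xy}|\le C\Lambda^5\Delta\le\Lambda^6\Delta$. This proves (26), and with it (21) at every step.

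The envelope (9) follows from the absorbing case at $t=N$. For $|x-o|\le L$ we have $N-t(x)\le10L$, so (26) gives $|T_{xx}|\le1/W$. Hence

$$
\sum_y\epsilon_y|G_{xy}|^2=|\mu_x|^2\big(\Phi+\epsilon_x|u_x|^2\big)\le C|\mu_x|^2/W .
$$

This statement concerns $H$ alone. It holds w.o.p. for all $o$ and all $E$ in a grid of spacing at most $N^{-2}$.

Given a bulk eigenfunction, choose a grid point with $|E_\lambda-E|\le N^{-2}$. Then $\psi_\lambda(x)=\sum_yG_{xy}(E_\lambda-E-i\epsilon_y)\psi_\lambda(y)$, and the Cauchy-Schwarz inequality gives

$$
\psi_\lambda(x)^2\le\frac{C|\mu_x|^2}{W}\Big(N^{-2}+\frac{\Lambda^{30}W}b\|\psi_\lambda\|_B^2\Big).
$$

There are at least $\min(N,L)$ choices of $o$ within distance $L$ of $x$. By normalization, one of them has $\|\psi_\lambda\|_B^2\le(4b+1)/\min(N,L)$. Therefore

$$
\psi_\lambda(x)^2\le\frac{C\Lambda^{60}}{N_l\,[(E_\lambda-\eta_x)^2+W^{-2}]}. \tag{28}
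$$

Since $|H_{xx}-\eta_x|\le1/W$, this proves (9).

For the localization bound (10) we use the lossless case. Fix a source $x$ with $x+R\le N-b$, and let $\Phi_t$ be its flux in configuration $t\ge x$. The initial flux, at $t=x$, is at most $C/W$ by (26). By (16), $\Phi_t=\operatorname{Im}G_{xx}/|\mu_x|^2$. At a step $n>x$, formula (17) therefore gives

$$
\Phi_n=\hat\Phi+\operatorname{Im}[pX(\mu_n)],\qquad\Phi_{n-1}=\hat\Phi+\operatorname{Im}[pX(\nu_n)],\qquad p=\hat T_{nx}^2\,\mu_x^2/|\mu_x|^2 .
$$

By (24), $|p|\le C\Lambda^3W\Phi_{n-1}/b$. Thus $\hat\Phi$ and $\Phi_n$ both equal $\Phi_{n-1}(1+O(\Lambda^{-37}))$. If the initial flux vanishes, it stays zero. Otherwise $q_n=p/\hat\Phi$ satisfies $|q_n|\le\Lambda^4W/b$, and

$$
\ln\frac{\Phi_n}{\Phi_{n-1}}=\ln\big(1+\operatorname{Im}[q_nX(\mu_n)]\big)-\ln\big(1+\operatorname{Im}[q_nX(\nu_n)]\big). \tag{29}
$$

We split the sum of (29) over $R$ steps as in (27). To define the martingales, set $q_n=0$ unless $\hat\Phi>0$, $|q_n|\le\Lambda^4W/b$ and $|\tau|\le2\Lambda^6b^{-1/2}$. Their increments are at most $1$, and their total conditional variances are at most $CR\Lambda^8/l$. Both are therefore at most $C\Lambda^{21/2}$ w.o.p.

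For the averages we use $d-d^2\le\ln(1+d)\le d-d^2/4$, valid for $|d|\le1/2$, and $2(\operatorname{Im}z)^2=|z|^2-\operatorname{Re}z^2$. By (18), for large $W_0$ the average of (29) at fixed $q_n,\tau$ is at most

$$
C|q_n||\tau|^3-2c|q_n|^2\le-c|q_n|^2+C|\tau|^6\le-c|q_n|^2+C\Lambda^{-4}/l. \tag{30}
$$

It remains to show that $q_n$ is often large. In configuration $n-1$, let $O=\{y\ge n\}$ be the set of open sites. The vector $(m^{-1}-Q)u$ vanishes on $O$. Pairing it with $u$ on $O$ and taking the imaginary part gives $\Phi_{n-1}\le\|V\|\,\|u\|_O\|u\|_{\mathcal N_n}$. Since $\|u\|_O^2\le C\Phi_{n-1}/W$, it follows that

$$
\Phi_{n-1}\le C\|u\|^2_{\mathcal N_n}/W. \tag{31}
$$

Let $Y\subset(x,x+R]$ consist of $\Lambda$ consecutive sites. While these sites are being closed, $u^Y$ and $F=\max_Y|f^Y_y|$ do not change, and the flux changes by at most a factor $2$. When the site supplied by the second part of (19) is reached, (22) and (31) bound the flux by $CbF^2/W$. When the site $n$ attaining $F$ is reached, (22) gives $|\hat T_{nx}|=|f_n(1-\nu_n\tau)|\ge F/2$. Hence every such $Y$ contains a step with $|q_n|^2\ge cW^2/b^2=c/l$.

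The sum of the averages (30) is thus at most $-cR/(\Lambda l)\le-c\Lambda^{11}$, which dominates the martingales. We conclude that $\Phi_{x+R}\le e^{-\Lambda^{10}}$ w.o.p.

We next pass to the true resolvent $\mathcal G=(H-E)^{-1}$. The Wegner estimate, which follows from (5), gives $\|\mathcal G\|\le e^\Lambda$ and $\|(H^{(x)}-E)^{-1}\|\le e^\Lambda$ w.o.p. The latter implies $|\mathcal G_{xx}|^{-1}\le Ce^\Lambda$.

In configuration $x+R$, the matrix $M=m^{-1}-Q-(H-E)$ is diagonal, supported on the open sites, and of norm at most $CW$. We have

$$
\mathcal Ge_x=\mu_x(u+\mathcal GMu),\qquad\sum_{y>x+R}|u_y|^2\le C\Phi_{x+R}.
$$

Thus $\sum_{y>x+R}|\mathcal G_{yx}/\mathcal G_{xx}|^2\le e^{-\Lambda^9}$. If instead $x+R>N-b$, there are no sites beyond $x+2R$. The ensemble is invariant under reflection, so for every $x$ and every fixed bulk $E$,

$$
Z_x(E):=\sum_{|y-x|>2R}|\mathcal G_{yx}/\mathcal G_{xx}|^2\le e^{-\Lambda}\qquad\text{w.o.p.} \tag{32}
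$$

The ratios in (32) are the components of $-(H^{(x)}-E)^{-1}v$, where $v$ is the off-diagonal part of column $x$. They do not depend on $\eta_x$. At $E=E_\lambda$ they equal $\psi_\lambda(y)/\psi_\lambda(x)$. Set $Z_x=\infty$ on the spectrum of $H^{(x)}$. Then (5) and (32) give

$$
\Big\langle\sum_x\ \sum_{|E_\lambda|\le(1-\kappa)W}\psi_\lambda(x)^2\,\mathbf 1\{Z_x(E_\lambda)>e^{-\Lambda}\}\Big\rangle\le Ne^{-c\Lambda}.
$$

An eigenfunction violating (10) contributes at least $1/N$ to this sum, through the term $x=x_\lambda$. Markov's inequality proves (10).

The IPR is now obtained by counting spikes. From (28),

$$
\xi_\lambda^{-1}\le\max_x\psi_\lambda(x)^2\le C\Lambda^{60}W^2/N_l,
$$

which gives the lower bound in (11).

For the upper bound, let $J$ be the set of sites within $2R$ of $x_\lambda$, so that $b\le|J|\le C\Lambda^{12}N_l$. Put $K=\Lambda^{73}$. Because the $\eta_x$ are evenly spread, the sum of $(\eta_x-E_\lambda)^{-2}$ over the sites of $J$ with $|\eta_x-E_\lambda|>K/W$ is at most $C|J|/K$. By (28), these sites carry weight at most $C\Lambda^{72}/K\le1/4$.

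The other sites of $J$ number at most $CK|J|/W^2$, and by (10) they carry weight at least $1/2$. The Cauchy-Schwarz inequality gives $\xi_\lambda\le C\Lambda^{85}N_l/W^2$. This completes the proof of (9)–(11).

When $b$ and $W$ grow as powers of $N$, the bounds (11) fix the exponents exactly: $\alpha=2$ for $N\le l$ and $\beta=4$ for $N\ge l$. The smaller values fitted in [5] are therefore not asymptotic, as those authors expected. We have not optimized the powers of $\Lambda$. The argument gives neither the numerical prefactor of $\xi$, for which the $\sigma$-model makes a prediction [6,7], nor the level spacing statistics.

We close with the TIP problem. The correspondence of [4,5] is $b\sim l_1^2$ and $W\sim\sqrt{l_1}\,V_0/U$, where $l_1$ is the one-particle localization length, $V_0$ the hopping and $U$ the interaction. Under it, (11) becomes $\xi\sim(U/V_0)^4l_1^2$ in the localized regime, up to logarithms, and (9) says that each pair state is concentrated on a shell of noninteracting energies of Breit-Wigner width. These statements are now established for the matrix model. The reduction of the two-particle Hamiltonian to (1) neglects correlations between matrix elements and remains an assumption.

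---

[1] G. Casati, L. Molinari and F. Izrailev, Phys. Rev. Lett. **64**, 1851 (1990); Y. V. Fyodorov and A. D. Mirlin, Phys. Rev. Lett. **67**, 2405 (1991).

[2] H.-T. Yau and J. Yin, arXiv:2501.01718; L. Erdős and V. Riabov, arXiv:2506.06441.

[3] R. Drogin, arXiv:2508.05802, building on J. Schenker, Commun. Math. Phys. **290**, 1065 (2009).

[4] D. L. Shepelyansky, Phys. Rev. Lett. **73**, 2607 (1994).

[5] Ph. Jacquod and D. L. Shepelyansky, Phys. Rev. Lett. **75**, 3501 (1995).

[6] Y. V. Fyodorov and A. D. Mirlin, Phys. Rev. B **52**, R11580 (1995).

[7] K. Frahm and A. Müller-Groeling, Europhys. Lett. **32**, 385 (1995).

[8] P. von Soosten and S. Warzel, Lett. Math. Phys. **109**, 905 (2019).

[9] L. Benigni, Ann. Inst. H. Poincaré Probab. Stat. **56**, 2822 (2020); G. Cipolloni, L. Erdős and J. Henheik, arXiv:2607.02446; Y. V. Fyodorov, M. Shcherbina and T. Shcherbina, arXiv:2611.12858.

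[10] S. K. Truong, F. Yang and J. Yin, arXiv:2503.11382; J. Yin, arXiv:2611.09776.

[11] H. Kohler, H.-J. Sommers and S. Åberg, arXiv:0912.3174.

[12] M. Aizenman and S. Warzel, arXiv:1312.7769.

[13] F. Wegner, Z. Phys. B **44**, 9 (1981); B. Simon and T. Wolff, Commun. Pure Appl. Math. **39**, 75 (1986).

[14] P. Lloyd, J. Phys. C **2**, 1717 (1969).

[15] For random matrices, see T. Tao and V. Vu, Acta Math. **206**, 127 (2011).

[16] T. J. Lyons and W. Zheng, Astérisque **157–158**, 249 (1988).

[17] M. Disertori, T. Spencer and M. R. Zirnbauer, Commun. Math. Phys. **300**, 435 (2010).

[18] OpenAI, *Absolutely Continuous Spectrum for Weak-Disorder Anderson Models in Dimensions at Least Three*, preprint, github.com/openai/math (2026).

[19] R. Vershynin, *High-Dimensional Probability* (Cambridge University Press, 2018).

[20] D. A. Freedman, Ann. Probab. **3**, 100 (1975).
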